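\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\setenumerate[1]{label=(\roman*)}
\usepackage{hyperref}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\RP{{\mathbb{RP}}}
\newcommand\CP{{\mathbb{CP}^2}}
\newcommand\CPb{{\overline{\mathbb{CP}}{}^2}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\sign}{sign}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The local and the stable Hauptvermutung in dimension four]{The local and the stable Hauptvermutung for four-dimensional polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that two homeomorphic compact polyhedra of dimension four, with arbitrary singularities, become piecewise-linearly homeomorphic after finitely many connected sums with $\CP$ and $\CPb$ at nonsingular points.
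The main step is to show that the link of a point in such a polyhedron is a topological invariant.
It follows that, up to dimension four, homeomorphic subanalytic germs are subanalytically homeomorphic.
No orientability is assumed, and all three statements are false in dimension five.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact polyhedron and let $x$ be a point of $X$.
A neighborhood of $x$ is piecewise-linearly (PL) homeomorphic to the open cone $cK$ over a compact polyhedron $K$, the \emph{link} of $x$, which is well-defined up to PL homeomorphism.
The classical \emph{Hauptvermutung} of Steinitz and Tietze predicted that the topology of $X$ determines its PL structure.
This is true up to dimension three, by theorems of Moise \cite{Moi52} for manifolds and of Brown \cite{Bro69} for polyhedra.

In higher dimensions the prediction can fail locally, because links are not topological invariants.
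This is how Milnor \cite{Mil61} disproved it, and by the Double Suspension Theorem \cite{Edw06,Can79} this already happens in dimension five.
It can also fail globally, and in dimension four it does so for manifolds, by the work of Donaldson \cite{Don87}.
However, Wall \cite{Wal64}, Gompf \cite{Gom84} and Kreck \cite{Kre99} showed that the difference between two homeomorphic compact PL $4$-manifolds disappears after suitable connected sums.
This leaves the question of whether the singularities of a $4$-dimensional polyhedron are a further source of counterexamples.
We prove that they are not, beginning with the local statement.

\begin{maintheorem}\label{thm:local}
Let $K$ and $L$ be compact polyhedra of dimension at most $3$.
The following are equivalent:
\begin{enumerate}
\item\label{germ} The germs of $cK$ and $cL$ at their vertices are homeomorphic;
\item\label{prod} The products $K\times\R$ and $L\times\R$ are homeomorphic;
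\item\label{top} The polyhedra $K$ and $L$ are homeomorphic;
\item\label{pl} The polyhedra $K$ and $L$ are PL homeomorphic.
\end{enumerate}
The same holds if $K$ and $L$ are endowed with finite families of subpolyhedra, which all homeomorphisms are required to respect.
\end{maintheorem}

The implications $\ref{pl}\Rightarrow\ref{top}\Rightarrow\ref{germ}$ are clear, and $\ref{germ}\Rightarrow\ref{prod}$ is Kwun's theorem on the uniqueness of open cone neighborhoods \cite{Kwu64}.
What we have to prove is $\ref{prod}\Rightarrow\ref{pl}$.
This is known when $K$ and $L$ are closed orientable $3$-manifolds: they are then $h$-cobordant, hence homeomorphic by geometrization and a theorem of Turaev \cite[Theorem~1.4]{Tur88} (see also \cite{KS92,HJ18}).
That argument was used by Chernov and Nemirovski \cite{CN13} for spacetimes, and by Fantini and Pichon \cite{FP25} for isolated complex surface singularities.
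To our knowledge, it has not been extended to singular $3$-dimensional links, and the obstruction theory of Anderson and Hsiang \cite{AH80} for polyhedra is a high-dimensional one.

By triangulating, we obtain the following version of Theorem~\ref{thm:local} for real singularities.
It applies in particular to complex surface germs with non-isolated singularities; for isolated ones see \cite[Theorem~B]{FP25} and \cite{Tro24}.

\begin{maintheorem}\label{thm:germs}
Let $(X,0)$ and $(Y,0)$ be closed subanalytic germs of dimension at most $4$.
The following are equivalent:
\begin{enumerate}
\item The germs $(X,0)$ and $(Y,0)$ are homeomorphic;
\item The links of $(X,0)$ and $(Y,0)$ are homeomorphic;
\item The germs $(X,0)$ and $(Y,0)$ are subanalytically homeomorphic.
\end{enumerate}
Moreover, if two continuous subanalytic functions $u\colon(X,0)\to(\R,0)$ and $v\colon(Y,0)\to(\R,0)$ satisfy $u=v\circ\phi$ for a homeomorphism $\phi$, then they do so for a subanalytic one.
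\end{maintheorem}

We then turn to the global problem.
The points at which a polyhedron $X$ is a topological $4$-manifold form a PL manifold.
Denote by $X(r)$ the polyhedron obtained from $X$ by taking the connected sum of each component of this manifold with $r$ copies of $\CP\#\CPb$.
Our main result is the following \emph{stable Hauptvermutung}.

\begin{maintheorem}\label{thm:stable}
Let $X$ and $Y$ be homeomorphic compact polyhedra of dimension at most $4$.
Then $X(r)$ and $Y(r)$ are PL homeomorphic for all $r$ large enough.
\end{maintheorem}

Here is the plan of the proofs.
We never try to straighten a homeomorphism by an isotopy.
Instead, we regard it as a stratified homotopy equivalence and deform it, one stratum at a time, for as long as only curves and surfaces are involved.
What remains is a collection of homotopy equivalences between compact $3$-manifolds, each of which is a homeomorphism on the boundary.
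These manifolds may be reducible, have compressible boundary, and contain two-sided projective planes.
In Section~\ref{sec:3mfds} we replace such maps by homeomorphisms, using Davis's reflection trick for the aspherical parts and $\rho$-invariants for the spherical summands.
The latter is the only step where a homotopy equivalence would not be enough.
Theorems~\ref{thm:local} and~\ref{thm:germs} are deduced in Section~\ref{sec:local}.
In Section~\ref{sec:stable} we construct a PL homeomorphism near the singular set of $X$, and extend it to $X(r)$ by Kreck's modified surgery.

\section{Homotopy equivalences of $3$-manifolds}\label{sec:3mfds}

Throughout this section, $h\colon M\to N$ is a homotopy equivalence between compact connected $3$-manifolds which restricts to a PL homeomorphism $\partial M\to\partial N$.
The boundaries may be empty.
Being a homotopy equivalence of pairs, $h$ preserves the orientation characters, and its lifts to the universal covers have degree $\pm1$.
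We write $\Z^w$ for the integers twisted by the orientation character, and $I=[0,1]$.
We use freely Perelman's geometrization theorem and the equivalence of the topological, PL and smooth categories for $3$-manifolds.

Attach cells of dimension at least $3$ to $N$ to obtain an aspherical space $BN$.
We call a PL homeomorphism $f\colon M\to N$ a \emph{substitute} for $h$ if there is a homotopy $H\colon M\times I\to BN$ from $h$ to $f$, constant on $\partial M$, such that
\[
H_*[M\times I]=0\quad\text{in }H_4(BN,N;\Z^w).
\]
In particular $f=h$ on $\partial M$, which is all that we need for Theorem~\ref{thm:local}.
The rest of the definition will be used in Section~\ref{sec:stable}.

\begin{proposition}\label{prop:3mfds}
Assume that the isomorphism $h_*\colon\pi_1(M)\to\pi_1(N)$ is induced by a homeomorphism $\Phi\colon\Int M\times\R\to\Int N\times\R$.
Then $h$ has a substitute.
\end{proposition}

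Let us first recall how $M$ decomposes; we refer to \cite{Hem76,Eps61,KM92} for details.
By the prime decomposition, $M$ is obtained from a disjoint union of irreducible manifolds, its \emph{summands}, by removing pairs of balls and gluing in copies of $S^2\times I$, which we call \emph{necks}.
Each sphere in $\partial M$ gives a summand which is a ball, and we allow $S^3$ as a summand only if there is no other.
Cut each summand along a maximal family of disjoint, pairwise non-parallel, two-sided projective planes in its interior, and cone off the new boundary components.
We call the resulting orbifolds the \emph{pieces} of $M$.

In a piece, every sphere bounds a ball and every two-sided projective plane bounds a cone.
By the equivariant sphere theorem \cite{MSY82}, the orientable cover of a piece is thus an irreducible manifold, which is aspherical unless it is closed with finite fundamental group.
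In the latter case the piece is a spherical manifold or, by \cite{Eps61,Liv63}, the suspension of $\RP^2$.
Therefore each summand is of one of three types:
\begin{enumerate}[label=(\alph*)]
\item a spherical manifold $S^3/G$, with $G\subset SO(4)$;
\item the manifold $\RP^2\times S^1$;
\item a manifold all of whose pieces are aspherical.
\end{enumerate}
The universal cover of the interior of any piece is $S^3$ or $\R^3$, by \cite{Wal68} and geometrization.

For the aspherical pieces we use the following known rigidity theorem.
It is due to Zimmermann \cite{Zim86} for quotients of Haken manifolds.
The remaining orbifolds are geometric by \cite{MS86,DL09}, so that Mostow rigidity and the rigidity of Seifert fibrations apply to them.

\begin{theorem}\label{thm:rigidity}
Let $O$ and $O'$ be closed $3$-orbifolds, not necessarily orientable, that are finitely covered by aspherical manifolds.
Then every isomorphism between their orbifold fundamental groups is induced by an equivariant homeomorphism between their universal covers.
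\end{theorem}

The next lemma deals with the spherical summands.
Since $\Int M$ need not be compact, we have no $h$-cobordism between $M$ and $N$ at our disposal.
We use a cobordism between two doubles instead, with a local system that sees only one half of each double.

\begin{lemma}\label{lem:spherical}
Let $P=S^3/G$ and $Q=S^3/G'$ be summands of $M$ and $N$, and assume that $\Phi_*$ restricts to an isomorphism $\theta\colon G\to G'$.
Then $\theta$ is the conjugation by an element of $O(4)$.
\end{lemma}

\begin{proof}
Recall that a unitary representation $V$ of the fundamental group of a closed oriented $3$-manifold has a $\rho$-invariant \cite{APS75}.
It is additive under connected sums, and it vanishes on $S^1\times S^2$ and for trivial $V$.
If $W$ is a compact oriented topological $4$-manifold and $V$ is a representation of $\pi_1(W)$ with finite image, then
\begin{equation}\label{eq:rho}
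\rho(\partial W,V)=\dim V\cdot\sign(W)-\sign_V(W);
\end{equation}
see \cite[Chapter~14B]{Wal99} for the topological category.

Let $M_G$ and $N_{G'}$ be the covers of $\Int M$ and $\Int N$ associated with $G$ and $G'$, and lift $\Phi$ to a homeomorphism $M_G\times\R\to N_{G'}\times\R$.
The manifold $M_G$ contains a copy $P^\circ$ of $P$ minus an open ball, and $M_G\setminus P^\circ$ is simply connected.
Set
\[
U=(M_G\times\R)\setminus(P^\circ\times\{0\}).
\]
Then $U$ has the homotopy type of two copies of $M_G$ glued along the complement of $P^\circ$.
Hence $\pi_1(U)=G_+*G_-$, and each factor maps isomorphically onto $\pi_1(M_G\times\R)=G$.
Let $\xi\colon\pi_1(U)\to G$ be the identity on $G_+$ and trivial on $G_-$, and let $V$ be a unitary representation of $G$.

By excision, the group $H_2\big(U,(M_G\setminus P^\circ)\times\R;V\circ\xi\big)$ is the sum of two groups of the form $H_2(P^\circ,\partial P^\circ;V')\cong H^1(P^\circ;V')$, which vanish because $G$ is finite.
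So every twisted $2$-cycle of $U$ is homologous to one in $(M_G\setminus P^\circ)\times\R$, where any two cycles can be separated by a translation.
It follows that all signatures in \eqref{eq:rho} vanish for any compact $W\subset U$.

Now $N_{G'}$ is a connected sum, along a tree, of $Q$ with copies of $S^3$ and $\R^3$.
It is thus exhausted by compact manifolds $A$ obtained by removing finitely many open balls from $Q$.
Choose $A$ and $t$ so large that the interior of $\Phi^{-1}(A\times[-t,t])$ contains a regular neighborhood of $P^\circ\times\{0\}$, and let $W$ be the region between the two.
The inner boundary of $W$ is $P\#(-P)$, and its $\rho$-invariant for $V\circ\xi$ is $\pm\rho(P,V)$.
The outer boundary is the double of $A$, and its $\rho$-invariant is
\[
\pm\big(\rho(Q,V\circ\alpha)-\rho(Q,V\circ\beta)\big),
\]
where $\alpha,\beta\colon G'\to G$ are the restrictions of $\xi$ to the two halves.
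A finite subgroup of $G_+*G_-$ is conjugate into a factor, so each of $\alpha$ and $\beta$ is either trivial or conjugate to $\theta^{-1}$.
By \eqref{eq:rho} we get
\[
\rho(P,V)=\epsilon\,\rho(Q,V\circ\theta^{-1})
\]
for all $V$, with $\epsilon\in\{0,1,-1\}$ independent of $V$.
If $\epsilon=0$, then all $\rho$-invariants of $P$ vanish, and by exchanging $M$ and $N$ so do those of $Q$.
We can therefore always take $\epsilon=\pm1$.

For $g\in G\setminus\{1\}$ with rotation angles $a$ and $b$, set $\nu(g)=\cot(a/2)\cot(b/2)$.
Up to a universal sign, we have $\rho(P,V)=|G|^{-1}\sum_{g\neq1}(\operatorname{tr}V(g)-\dim V)\,\nu(g)$ by \cite{APS75}.
Hence $\nu=\nu\circ\theta$, possibly after reversing the orientation of $Q$.
By a theorem of Atiyah, Bott and Milnor (see the proof of \cite[Theorem~7.27]{AB68}, or \cite[Chapter~14E]{Wal99}), a free orthogonal action of a finite cyclic group on a sphere is determined up to conjugacy by the function $\nu$.
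So $g$ and $\theta(g)$ have the same trace for every $g\in G$, which proves the lemma.
\end{proof}

Given a two-sided projective plane in $N$, the \emph{rotation} along it is the homeomorphism supported in a collar $\RP^2\times I$ and defined there by a generator of $\pi_1(SO(3))$; such maps were studied by Hendriks \cite{Hen77}.

\begin{lemma}\label{lem:rotation}
Let $f\colon M\to N$ be a PL homeomorphism.
Assume that $f$ and $h$ have lifts $\widetilde M\to\widetilde N$ that are equivariant for the same isomorphism, have the same degree, and agree on $\partial\widetilde M$.
Then the composition of $f$ with suitable rotations is a substitute for $h$.
\end{lemma}

\begin{proof}
The two lifts are equivariantly homotopic, relative to $\partial\widetilde M$, in the contractible universal cover of $BN$.
This gives a homotopy $H$ and a class $\delta=H_*[M\times I]$.
The boundary of $\delta$ in $H_3(N;\Z^w)$ is zero: this group vanishes if $\partial N\neq\emptyset$, and otherwise we use the equality of the degrees.
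Hence $\delta$ comes from $H_4(\pi_1(N);\Z^w)$.

The group $\pi_1(N)$ splits as a graph of groups whose vertex groups are those of the pieces.
The edge groups are trivial or generated by an orientation-reversing involution, so their third homology with coefficients in $\Z^w$ vanishes, and $H_4(\pi_1(N);\Z^w)$ is generated by the homology of the vertex groups.
The group of a spherical manifold has no fourth homology.
A classifying space for an aspherical piece is obtained by replacing each of its cones by $\RP^\infty$.
Therefore $H_4(\pi_1(N);\Z^w)$ is generated by classes $[\RP^4]$ of order at most two, one for each of the projective planes along which we have cut.

Composing $f$ with the rotation along such a plane adds to $\delta$ the class of the nontrivial $\RP^2$-bundle over $S^2$.
This bundle is the real blowup $\CP\#\RP^4$ of $\CP$ at a point, so its class is $[\RP^4]$.
We can thus make $\delta$ vanish.
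\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:3mfds}]
Fix a lift $\tilde h\colon\widetilde M\to\widetilde N$ and orientations for which it has degree $1$.
We construct a homeomorphism as in Lemma~\ref{lem:rotation}.

\smallskip
\emph{Step 1: the reflection trick.}
We follow \cite[Chapter~11]{Dav08}.
Choose a flag triangulation of $\partial M$, transport it to $\partial N$ by $h$, and declare its dual $2$-cells to be mirrors meeting at right angles.
This turns $M$ into a closed orbifold.
Its group is $\Gamma=C\rtimes\pi_1(M)$, where $C$ is the right-angled Coxeter group of the lifted triangulation of $\partial\widetilde M$.
Its universal cover $\mathcal M$ is tiled by \emph{chambers}, the translates of $\widetilde M$ under $C$.
Define $\Gamma'$ and $\mathcal N$ similarly.
Then $\tilde h$ induces an isomorphism $\theta\colon\Gamma\to\Gamma'$ and extends to a $\theta$-equivariant map $\mathcal M\to\mathcal N$ of degree $1$.

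With its mirrors, each aspherical piece becomes a closed orbifold which is finitely covered by an aspherical manifold, so its group is one-ended.
By a \emph{lift} of a piece or of a summand, we mean a component of its preimage in $\mathcal M$, with balls glued along its boundary spheres.
The lifts of the pieces are the vertices of a tree on which $\Gamma$ acts with edge stabilizers of order at most two.
Hence the stabilizers of the aspherical ones are the maximal finitely generated one-ended subgroups of $\Gamma$.
Similarly, the stabilizers of the lifts of the summands other than $S^3$ are the freely indecomposable free factors of $\Gamma$ other than $1$ and $\Z$, and they detect the type of the summand.
Therefore $\theta$ induces equivariant bijections between these lifts in $\mathcal M$ and in $\mathcal N$.
If the only summand is $S^3$, we choose any equivariant bijection between its lifts.

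\smallskip
\emph{Step 2: the pieces.}
By Theorem~\ref{thm:rigidity} and Lemma~\ref{lem:spherical}, there is a $\theta$-equivariant family of homeomorphisms between corresponding lifts of aspherical pieces and of spherical summands.
Let us show that they can be taken to preserve the orientation.

Suppose first that the piece has mirrors.
By equivariance, we may consider a lift meeting $\widetilde M$ in one of its own chambers $D$.
Let $S$ be the set of reflections in the mirrors of $D$.
A reflection fixes a single vertex of the tree, so the corresponding lift meets $\widetilde N$ in a chamber $D'$, whose set of reflections is $S'=\theta(S)$.
Our homeomorphism sends $D$ to $\gamma D'$ for some $\gamma\in\langle S'\rangle$ with $\gamma S'\gamma^{-1}=S'$.
The generators of a right-angled Coxeter group are pairwise non-conjugate, so $\gamma$ is central in $\langle S'\rangle$.
A surface without boundary is not a simplicial cone, so this center is trivial.
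Thus $D$ is sent to $D'$, and each mirror of $D$ is sent to its image under $\tilde h$.
By the Alexander trick, applied cell by cell, an equivariant isotopy makes the homeomorphism equal to $\tilde h$ on $\partial D$.
In particular, it preserves the orientation.

Suppose now that the piece has no mirrors.
The quotients of $\mathcal M$ and $\mathcal N$ by the orientation-preserving subgroups of $\Gamma$ and $\Gamma'$ are closed oriented $3$-manifolds $M^+$ and $N^+$, and $\tilde h$ induces a map $M^+\to N^+$ of degree $1$ which is an isomorphism on fundamental groups.
Our homeomorphism descends to a homeomorphism $P\to Q$ between summands of $M^+$ and $N^+$.
The group $H_3(\pi_1(M^+))$ is the direct sum of the groups $H_3(\pi_1(P_j))$ over all summands $P_j$, and the image of $[M^+]$ in it is $\sum_j[P_j]$.
So $\theta$ sends $[P]\in H_3(\pi_1(P))$ to $[Q]$.
The order of $[P]$ is that of $\pi_1(P)$.
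Hence the orientation is preserved, unless $P$ is $S^3$ or $\RP^3$, and in these two cases we can compose with a reflection.

\smallskip
\emph{Step 3: the summands.}
Consider two lifts of aspherical pieces that are glued along a sphere covering a projective plane, and let $\sigma$ be the involution stabilizing this sphere.
By Smith theory, an involution with an isolated fixed point in a contractible manifold has no other fixed point.
Hence $\theta(\sigma)$ fixes no two adjacent edges of the tree of $\mathcal N$.
Since it stabilizes the two corresponding lifts, these are adjacent, and they are glued at the images of the two cone points fixed by $\sigma$.
After an isotopy we may assume that our homeomorphisms preserve the cones.
They then induce two equivariant homeomorphisms between the gluing spheres, with the same effect on orientations.
These are equivariantly isotopic, because every homeomorphism of $\RP^2$ is isotopic to the identity.
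We can therefore glue, which takes care of the summands of type (c).

For a summand of type (b), the map $\theta$ is an automorphism of $\Z/2\times\Z$ that preserves the orientation character, so it is induced by a homeomorphism of the factor $S^1$.
It has two equivariant lifts that differ by the central involution, and we pick the one that preserves the orientation.

\smallskip
\emph{Step 4: the necks.}
The lifts of summands that meet $\widetilde M$ correspond to those that meet $\widetilde N$.
We saw this in Step~2 for summands with mirrors.
For the others, the retraction $\Gamma'\to\pi_1(N)$ shows that two subgroups of $\pi_1(N)$ that are conjugate in $\Gamma'$ are conjugate in $\pi_1(N)$.
We can thus forget the mirrors.
We are left with a $\pi_1(M)$-equivariant, orientation-preserving identification of the lifts of the summands in $\widetilde M$ with those in $\widetilde N$, which agrees with $\tilde h$ on the boundary.

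Choose a base point and a local orientation in each summand $M_j$.
The fundamental groupoid of $M$ on these points is the free product of the groups $\pi_1(M_j)$ and of the free groupoid generated by the necks.
Our identification gives an isomorphism onto the groupoid of $N$, which is the identity on each $\pi_1(M_j)$ and preserves the effect of paths on local orientations.
So the necks of $M$ and those of $N$ are two free bases of the same groupoid, relative to the groups $\pi_1(M_j)$.
By the description of the automorphisms of a free product \cite{FR41}, two such bases are related by finitely many moves of the following kind: invert an element, or multiply it by another element of the basis or by an element of some $\pi_1(M_j)$.
These multiplications are realized by sliding one foot of a neck in the interior of the manifold.
After the slides, the necks of $M$ and $N$ correspond and have the same effect on orientations, so the identification extends over them.
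The resulting homeomorphism satisfies the hypotheses of Lemma~\ref{lem:rotation}, and this concludes the proof.
\end{proof}

\section{Proof of Theorems~\ref{thm:local} and~\ref{thm:germs}}\label{sec:local}

We first prove the implication $\ref{prod}\Rightarrow\ref{pl}$ for homeomorphisms that respect a stratification, and then show that this hypothesis can always be met.

A \emph{stratified polyhedron} is a compact polyhedron $X$ with a filtration by subpolyhedra $\emptyset=X^{-1}\subset X^0\subset\dots\subset X^n=X$ satisfying the following condition.
Each point $x$ of the \emph{stratum} $X_i=X^i\setminus X^{i-1}$ has a neighborhood that is PL homeomorphic, compatibly with the filtrations, to $\R^i\times c\Lambda_x$, where $\Lambda_x$ is a stratified polyhedron of smaller dimension, the \emph{normal link} at $x$.
All maps and homotopies between stratified polyhedra are required to send $X_i$ to $Y_i$ for every $i$, and homotopy equivalences in this sense are simply called \emph{equivalences}.

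\begin{lemma}\label{lem:links}
An equivalence $h\colon X\to Y$ induces an equivalence $\Lambda_x\to\Lambda_{h(x)}$ for every $x\in X$.
\end{lemma}

\begin{proof}
Any map $h$ sends a small copy of $\Lambda_x$ to the complement of $\R^i$ in $\R^i\times c\Lambda_{h(x)}$, which projects onto $\Lambda_{h(x)}$.
Up to homotopy, the resulting map does not depend on the size of the copy and is compatible with compositions.
Given a homotopy $h_t$, cover the path $h_t(x)$ by finitely many charts.
This shows that the maps induced by $h_0$ and $h_1$ agree, up to homotopy and up to a composition of changes of charts, which are equivalences.
It remains to apply this to the two compositions of $h$ with a homotopy inverse.
\end{proof}

In order to argue by induction we need parameters.
Let $E\to B$ be a PL bundle of stratified polyhedra over a compact manifold.
We assume that $\dim E\leq3$, or that $\dim E=4$ and $B$ is a point.
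The strata of the fibers sweep out strata of $E$, which we index by their dimension.

We remove regular neighborhoods of these strata in order of increasing dimension.
Let $E_{\geq i}$ be what is left once the strata of dimension less than $i$ have been treated.
Its \emph{boundary} consists of its frontier and of its part over $\partial B$.
The stratum of dimension $i$ meets $E_{\geq i}$ in a compact manifold $Z_i$.
A regular neighborhood $T_i$ of $Z_i$ in $E_{\geq i}$, which we call a \emph{tube}, is the mapping cylinder of a block bundle $F_i\to Z_i$ whose fibers are the normal links \cite{Sto72}.
Since $\dim F_i\leq3$, either $\dim Z_i\leq1$ or the fibers have dimension at most one.
In both cases there is no difference between block bundles and fiber bundles.
So $F_i\to Z_i$ is again a PL bundle of stratified polyhedra, and it can be chosen compatible with the projection to $B$ and prescribed over $\partial Z_i$.
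A PL isomorphism of such bundles extends to a PL homeomorphism of the tubes.

A map of bundles which is an equivalence on each fiber is called a \emph{fiberwise equivalence}.
Let $h\colon E\to E'$ be one, over the identity of $B$.
All homotopies below are over $B$.

\begin{lemma}\label{lem:tube}
Assume that $h$ maps $E_{\geq i}$ to $E'_{\geq i}$, and restricts to a PL homeomorphism between neighborhoods of $\partial Z_i$ and $\partial Z'_i$ in their boundaries.
After a homotopy of $h|E_{\geq i}$ which is constant on the boundary, and for suitable tubes, the following holds:
\begin{enumerate}
\item $h$ maps $E_{\geq i+1}$ to $E'_{\geq i+1}$;
\item $h|T_i$ is the mapping cylinder of a fiberwise equivalence $F_i\to F'_i$, which covers a homotopy equivalence $Z_i\to Z'_i$ and is a PL homeomorphism over $\partial Z_i$;
\item if $i\leq2$, the map $Z_i\to Z'_i$ is a PL homeomorphism.
\end{enumerate}
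Moreover, the map $F_i\to F'_i$ may be changed by any fiberwise homotopy which is constant over $\partial Z_i$.
\end{lemma}

\begin{proof}
Choose tubes that correspond under $h$ over $\partial Z_i$.
Write their points as $(e,s)$, where $e\in F_i$ and $s\in I$ vanishes on $Z_i$, and let $p$ and $p'$ be the projections to $Z_i$ and $Z'_i$.
For $\epsilon$ small and $s\leq\epsilon$, the point $h(e,s)$ lies in $T'_i$ and $p'h(e,s)$ is close to $hp(e)$.
By joining these two points by short paths and lifting the paths, we may assume that $p'h=hp$ for $s\leq\epsilon$.
Then $h(e,s)=\big(u(e,s),v(e,s)\big)$ for $0<s\leq\epsilon$, where $v>0$ tends to zero with $s$.
The formula
\[
h_t(e,s)=\Big(u\big(e,(1-t)s+t\epsilon\big),\ (1-t)v(e,s)+ts\Big)
\]
defines a homotopy which is continuous along $Z_i$ and constant over $\partial Z_i$.
It ends at the mapping cylinder of $u(\cdot,\epsilon)$, which is a fiberwise equivalence by Lemma~\ref{lem:links}.

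Each fiber of $Z_i\to B$ is a deformation retract of a stratum of a fiber of $E$.
Hence $Z_i\to Z'_i$ is a homotopy equivalence on each fiber, and it is a PL homeomorphism on the boundary.
If $i\leq2$, it is homotopic to a PL homeomorphism, over $B$ and relative to $\partial Z_i$.
When the fibers are surfaces, $B$ is finite and this is the classical theorem of Dehn and Nielsen.
Otherwise it holds because the PL homeomorphisms of a circle, or of an arc relative to its ends, have the same homotopy type as its self-equivalences.
We lift this homotopy to a homotopy of $F_i\to F'_i$, follow it by any given fiberwise homotopy, and take mapping cylinders.

All these homotopies extend to $E_{\geq i}$ by means of a collar of the tube.
Finally, since $h^{-1}(Z'_i)=Z_i$, we have $h^{-1}(\{s\leq\delta\})=\{s\leq\delta\}$ for $\delta$ small, and we replace the tubes by these thinner ones.
\end{proof}

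\begin{lemma}\label{lem:straighten}
Assume that $\dim E\leq3$ and that $h$ is a PL homeomorphism over $\partial B$.
After a homotopy which is constant over $\partial B$, the map $h$ restricts to a PL homeomorphism $T_0\cup T_1\cup T_2\to T'_0\cup T'_1\cup T'_2$, and to a homotopy equivalence $Z_3\to Z'_3$ which is a PL homeomorphism on the boundary.
In particular, if $\dim E\leq2$ then $h$ is homotopic to a PL bundle isomorphism.
\end{lemma}

\begin{proof}
We argue by induction on $\dim E$, the empty case being trivial.
For $i=0,1,2$ in turn, apply Lemma~\ref{lem:tube}.
We have $\dim F_i<\dim E\leq3$, so by induction $F_i\to F'_i$ is homotopic to a PL bundle isomorphism, relative to its part over $\partial Z_i$.
This makes $h$ a PL homeomorphism on $T_i$, hence on the whole boundary of $E_{\geq i+1}$, and we can go on.
What is left at the end is $Z_3$, which is a deformation retract of the stratum of dimension three.
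\end{proof}

\begin{proposition}\label{prop:stratified}
Let $K$ and $L$ be stratified polyhedra of dimension at most $3$, and let $\Phi\colon K\times\R\to L\times\R$ be a homeomorphism sending $K_i\times\R$ onto $L_i\times\R$ for every $i$.
Then there is a stratum-preserving PL homeomorphism $K\to L$ which induces the same bijection as $\Phi$ on the connected components of the strata.
\end{proposition}

\begin{proof}
The composition of $\Phi|K\times\{0\}$ with the projection to $L$ is an equivalence.
Apply Lemma~\ref{lem:straighten} to it, with $B$ a point.
The stratum $K_3$ is the union of $Z_3$ and of an open collar, so it is homeomorphic to $\Int Z_3$, and similarly for $L_3$.
Hence $\Phi|K_3\times\R$ shows that Proposition~\ref{prop:3mfds} applies to each component of $Z_3$.
The substitutes that it provides extend the PL homeomorphism already defined on the tubes.
\end{proof}

Now let $X$ be any compact polyhedron of dimension at most $4$, possibly endowed with a finite family of subpolyhedra.
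Let $X_i$ be the set of points $x$ for which $i$ is the largest integer such that $(X,x)$ is homeomorphic to the germ at the origin of $\R^i\times c\Lambda$, for some compact polyhedron $\Lambda$.
Here the given subpolyhedra must be empty near $x$ or correspond to sets $\R^i\times c\Lambda'$, with $\Lambda'$ a subpolyhedron of $\Lambda$.
The sets $X^i=\bigcup_{j\leq i}X_j$ form the \emph{intrinsic filtration} of $X$.
By definition, it is preserved by homeomorphisms between open subsets.
The point of the next lemma is that its charts can be chosen to be PL.

\begin{lemma}\label{lem:intrinsic}
The intrinsic filtration makes $X$, and the link of each of its points, a stratified polyhedron.
The given subpolyhedra are unions of connected components of strata.
\end{lemma}

\begin{proof}
Triangulate $X$ compatibly with the subpolyhedra.
Each $X^i$ is a subcomplex of dimension at most $i$.
In a topological chart $\R^i\times c\Lambda$ at a point of $X_i$, the set $X^i$ is the axis $\R^i$, and the filtration is invariant under translations and dilations.
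In particular $X_i$ is a topological $i$-manifold, along which the topological type of $X$ is locally constant.
This gives the last assertion.

Let $\sigma$ be a $k$-simplex whose interior lies in $X_i$, let $L_\sigma$ be its link with the induced filtration, and let $S\subset L_\sigma$ be its link in $X^i$.
It is enough to show that $L_\sigma$ is a stratified polyhedron, and is PL homeomorphic to a join $S^{i-k-1}*\Lambda$ with $\Lambda$ stratified and $S$ corresponding to $S^{i-k-1}$.
We use descending induction on $k$.
The links of the simplices of $L_\sigma$ are the $L_\tau$ with $\tau\supsetneq\sigma$, so $L_\sigma$ is stratified by induction.
If $k=i$ there is nothing more to prove.

Suppose that $0<k<i$, so that $\dim L_\sigma\leq2$.
Then $S$ is a polyhedral homology manifold with the homology of $S^{i-k-1}$, hence a PL sphere.
For $s\in S$, let $\Lambda_s$ be the normal link of $L_\sigma$ at $s$.
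We claim that the inclusion $\Lambda_s\subset L_\sigma\setminus S$ is a homotopy equivalence on every stratum.
Indeed, it describes the inclusion of a small star of a point of $X_i$ near $\sigma$ into the star of an interior point of $\sigma$, with $X^i$ removed.
Inclusions of product neighborhoods in a topological chart are homotopy equivalences on every stratum.
The claim follows by nesting the two kinds of neighborhoods alternately, as in \cite[Lemma~2.2]{FP25}.
There are now three cases.
\begin{itemize}
\item If $S=S^2$, then $\Lambda_s$ is empty, so $L_\sigma=S$.
\item If $S=S^1$, then each component of $L_\sigma\setminus S$ is a contractible surface containing exactly one point of $\Lambda_s$.
It is thus a disc attached to $S$ by a homeomorphism, and $L_\sigma=S*\Lambda_s$.
\item If $S=\{s,s'\}$, remove small open stars of $s$ and $s'$.
Each component of a remaining stratum meets both $\Lambda_s$ and $\Lambda_{s'}$ in a single point, arc or circle, to which it is homotopy equivalent.
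So it is an arc, a square with its two vertical sides attached to such arcs, or an annulus.
Their union is $\Lambda_s\times I$, and $L_\sigma=S*\Lambda_s$.
\end{itemize}

Suppose finally that $0=k<i$.
The germ of $X$ at the vertex $\sigma$ is homeomorphic to its germ at a nearby interior point of an $i$-simplex $\tau$ of $X^i$.
Hence the cones over the stratified polyhedra $L_\sigma$ and $S^{i-1}*L_\tau$ have homeomorphic germs.
Kwun's theorem \cite{Kwu64} states that a homeomorphism between the germs of two cones at their vertices agrees, near the vertex, with a homeomorphism between the whole open cones.
It is constructed from the given germ and from radial homeomorphisms, so it respects all the conical subsets that the germ respects.
After removing the vertices, we conclude by Proposition~\ref{prop:stratified}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
We have just recalled why \ref{germ} implies \ref{prod}.
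By Lemma~\ref{lem:intrinsic} applied to the closed cone over $K$, the intrinsic filtration of $K\times\R$ comes from a stratification of $K$, and the same holds for $L$.
A homeomorphism $K\times\R\to L\times\R$ preserves the intrinsic filtrations, so Proposition~\ref{prop:stratified} yields a PL homeomorphism $K\to L$.
It respects the given subpolyhedra because they are unions of components of strata.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:germs}]
A closed subanalytic germ is subanalytically homeomorphic to the cone over a triangulation of its link \cite{Shi97}, so the three conditions are equivalent by Theorem~\ref{thm:local}.

By the triangulation theorem for functions \cite[Theorem~II.3.1]{Shi97}, we may assume that $X=cK$ and $Y=cL$, and that $u$ and $v$ are linear on the cone over each simplex.
Theorem~\ref{thm:local}, applied with the subpolyhedra where the functions are $\geq0$ and $\leq0$, gives a PL homeomorphism $f\colon K\to L$ that preserves their signs.
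Subdivide so that $f$ is simplicial.
For a vertex $a$ of $K$, set $\lambda_a=u(a)/v(f(a))>0$ if $u(a)\neq0$, and $\lambda_a=1$ otherwise.
Then $\phi\big(\sum t_aa\big)=\sum t_a\lambda_af(a)$ defines a PL homeomorphism $cK\to cL$ such that $u=v\circ\phi$.
\end{proof}

\begin{remark}
None of our three theorems extends to dimension five.
Indeed, let $H$ be a homology $3$-sphere that is not simply connected.
Its double suspension is homeomorphic to $S^5$ by \cite{Edw06,Can79}.
However, the link of a point of the suspension circle is the suspension of $H$, which is not a manifold, and connected sums away from this circle do not change it.
Counterexamples with isolated real analytic singularities exist in higher dimensions, see \cite{Kin76}.
\end{remark}

\section{Global homeomorphisms and stabilization}\label{sec:stable}

We now prove Theorem~\ref{thm:stable}.
Recall that PL $4$-manifolds have unique smoothings.
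We need the following consequence of Kreck's theory.

\begin{lemma}\label{lem:kreck}
Let $W$ and $W'$ be compact connected PL $4$-manifolds, and embed $W'$ in an aspherical space $BW'$ with the same fundamental group.
Let $c\colon W\to BW'$ be a map which induces an isomorphism on fundamental groups, preserves the orientation characters, and restricts to a PL homeomorphism $f\colon\partial W\to\partial W'$.
Assume that $c_*[W]=[W']$ in $H_4(BW',\partial W';\Z^w)$.
Then, for some integers $a,b,a',b'\geq0$, the map $f$ extends to a PL homeomorphism
\[
W\#\,a\CP\#\,b\CPb\longrightarrow W'\#\,a'\CP\#\,b'\CPb,
\]
which preserves the orientations if the manifolds are orientable.
\end{lemma}

\begin{proof}
Let $\Omega$ be the bordism group of closed smooth $4$-manifolds with a map to $BW'$ and a $w$-twisted orientation.
The oriented bordism groups vanish in degrees $1$, $2$ and $3$, so the kernel of $\Omega\to H_4(BW';\Z^w)$ is generated by $\CP$.
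Since $H_4(BW';\Z^w)$ injects into $H_4(BW',\partial W';\Z^w)$, the class of $W\cup_f(-W')$ lies in this kernel.
We make it vanish by adding copies of $\CP$ and $\CPb$ to $W$ and $W'$, with at least one $\CP$ on each side.

The universal covers are now not spin, so $\Omega$ is the bordism group of the common normal $1$-type of the two manifolds.
By \cite[Theorem~2]{Kre99}, a compatible diffeomorphism between the boundaries of two normal $1$-smoothings whose union is null-bordant extends to a compatible diffeomorphism, after connected sums with copies of $S^2\times S^2$.
We conclude because $\CP\#(S^2\times S^2)$ is diffeomorphic to $2\CP\#\CPb$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Let $\Phi\colon X\to Y$ be a homeomorphism.
By Lemma~\ref{lem:intrinsic}, it is an equivalence for the intrinsic stratifications.
We use the notation of Section~\ref{sec:local} with $E=X$ and $E'=Y$.

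For $i=0,1,2,3$ in turn, apply Lemma~\ref{lem:tube} and then, if $i\leq2$, apply Lemma~\ref{lem:straighten} to the fiberwise equivalence $F_i\to F'_i$ over $Z_i$.
This is possible at each stage, because $\partial Z_i$ lies in strata of dimension $i-1\leq2$ of the bundles $F_j$ with $j<i$, near which the map is already a PL homeomorphism.
Call $h$ the resulting map.
Let $W=X_{\geq4}$ and $W'=Y_{\geq4}$ be the compact $4$-manifolds left after removing all the tubes.
Then $h$ restricts to a homotopy equivalence $W\to W'$ that sends $\partial W$ to $\partial W'$.
Since $h$ is properly homotopic to $\Phi$ on the top stratum, it preserves the orientation characters and the twisted fundamental classes.

For $i\leq2$, the map $F_i\to F'_i$ is a PL homeomorphism, except on a compact $3$-manifold $M_i\subset F_i$ which is a bundle over $Z_i$.
The maps $M_i\to M'_i$ and $Z_3\to Z'_3$ are homotopy equivalences that are PL homeomorphisms on the boundary.
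We replace them by substitutes, one component at a time, as follows.

\smallskip
\emph{Over the points.}
Here $F_0$ is the union of the links of the points of $X^0$.
By Kwun's theorem, the germ of $\Phi$ at these points gives a homeomorphism $F_0\times\R\to F'_0\times\R$ in the homotopy class of $h|F_0$.
Hence Proposition~\ref{prop:3mfds} applies to $M_0$, as in the proof of Proposition~\ref{prop:stratified}.

\smallskip
\emph{Over the curves.}
Here $M_1$ is a surface bundle, and we need a substitute that preserves the fibers.
Over each circle, we deform $h$ to a PL homeomorphism on one fiber and cut along that fiber.
In suitable trivializations, $h$ is then a path of self-equivalences of a compact surface $S$, fixed on $\partial S$, from the identity to a PL homeomorphism.
By \cite{Eps66} there is a PL isotopy $f$, fixed on $\partial S$, with the same endpoints.

If $S$ is aspherical, the fundamental group of its space of self-equivalences fixed on $\partial S$ is trivial when $\partial S\neq\emptyset$, and is the center of $\pi_1(S)$ otherwise.
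The centers for the torus and the Klein bottle are realized by loops of homeomorphisms.
So we can choose $f$ homotopic to $h$ relative to the boundary, and it is then a substitute.
If $S$ is $S^2$ or $\RP^2$, the lifts of the two paths to $S^2$ that start at the identity consist of maps of degree $1$, so they have the same endpoint.
Then Lemma~\ref{lem:rotation} applies, and the rotation that it may require preserves the fibers.

\smallskip
\emph{Over the surfaces.}
The fibers of $M_2$ are arcs and circles.
As in the proof of Lemma~\ref{lem:tube}, the map $h$ is homotopic to a PL bundle isomorphism relative to $\partial M_2$.

\smallskip
\emph{Over the $3$-manifolds.}
The map $\Phi$ restricts to a homeomorphism between the strata $X_3\cong\Int Z_3$ and $Y_3\cong\Int Z'_3$, so $h|Z_3$ has a substitute by Proposition~\ref{prop:3mfds}.
The bundle $F'_3$ is a finite cover of $Z'_3$, and $F_3$ is its pullback by $h$.
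This cover extends to $BZ'_3$, so we can lift the homotopy in the definition of a substitute.
The class of the lifted homotopy is the transfer of zero, and we obtain a substitute for $h|F_3$ which covers the one for $h|Z_3$.

\smallskip
Every $F_i\to F'_i$ has now been replaced by a PL bundle isomorphism, and nothing has changed where two tubes meet.
Passing to mapping cylinders, we obtain a PL homeomorphism
\[
f\colon T_0\cup\dots\cup T_3\longrightarrow T'_0\cup\dots\cup T'_3 .
\]
It remains to extend $f$ stably over $W$, which we may assume to be connected.

The manifold $\partial W$ is cut along surfaces into $3$-manifolds $M$, on each of which $f$ is equal to $h$ or is a substitute for $h\colon M\to M'$.
Each map $M'\to BW'$ extends to $BM'$.
So the homotopies in the definition of a substitute combine into a homotopy $\partial W\times I\to BW'$ from $h$ to $f$, whose class in $H_4(BW',\partial W';\Z^w)$ is zero.
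Inserting it in a collar of $\partial W$ turns $h$ into a map $c\colon W\to BW'$ with $c|\partial W=f$ and $c_*[W]=h_*[W]=[W']$.
We can therefore apply Lemma~\ref{lem:kreck}.

Since $W$ and $W'$ have the same Euler characteristic, we have $a+b=a'+b'$.
If they are orientable, they also have the same signature, so $a=a'$ and $b=b'$.
If they are not, summing with $\CP$ or with $\CPb$ gives the same result, and we may assume the same equalities.
By adding further summands on both sides, we make all these integers equal to any large enough $r$, simultaneously for all components of $W$.
The resulting extension of $f$ is a PL homeomorphism $X(r)\to Y(r)$.
\end{proof}

\begin{remark}
The proof shows that the singular sets of $X$ and $Y$ have PL homeomorphic regular neighborhoods, without any stabilization.
It also applies when $\Phi$ respects finite families of subpolyhedra, provided that the sums are taken in every component of the top intrinsic stratum.
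For instance, it covers pairs formed by a compact $4$-manifold and an arbitrary subcomplex.
For smooth surfaces in $4$-manifolds, related stabilization results are due to Cha and Kim \cite{CK23} and to Galvin \cite{Gal24}.
\end{remark}

\begin{remark}
One cannot replace $\CP\#\CPb$ by $S^2\times S^2$ in Theorem~\ref{thm:stable}, because Kreck \cite{Kre84} constructed homeomorphic non-orientable smooth $4$-manifolds that remain distinct after any number of such sums.
For orientable manifolds $S^2\times S^2$ is enough by \cite{Gom84}.
We do not know whether it is enough for all polyhedra whose top stratum is orientable.
\end{remark}

\end{document}
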